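\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OP}{\operatorname}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\mm}{\mathfrak{m}}

\title[Highest weights for Fukaya categories]{Highest weights for Fukaya categories and generation for spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

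\begin{abstract}
Let $G$ be a compact Lie group of semisimple rank $r$, acting on a monotone symplectic manifold $X$ with moment map $\mu$. To each summand of the Fukaya category of $X$ over $\CC$ we attach a \emph{highest weight}, one of the $2^r$ monotone coadjoint orbits $O$, and we show that the summand is carried by $\mu^{-1}(O)$. The generation theorem of Evans and Lekili concerns the summands with $O=0$; we prove its analogue for all the others. We deduce that, if $X$ is a Fano spherical variety for a group with simple factors of type $A$, $B$ or $D$, then its extended Fukaya category is split-generated by finitely many explicit Lagrangians and has quantum cohomology as its Hochschild cohomology. For other groups, this conclusion is reduced to a non-vanishing statement about flag varieties. The proofs combine the moment correspondence with Peterson's stratification of $\OP{Spec}H_*(\Omega G)$.
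\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The quantum cohomology of a closed monotone symplectic manifold is a product of local rings, called its \emph{blocks}, and the Fukaya category decomposes in the same way. One expects each summand to be split-generated by a few Lagrangians, and to have the corresponding block as its Hochschild cohomology. Proofs of homological mirror symmetry usually begin here. However, no general reason is known for a summand to contain any non-zero object.

Evans and Lekili \cite{EL} found such a reason in the presence of symmetry. They showed that if a compact group acts freely on the zero level of its moment map, then this level set controls every block that it detects. For a torus it detects them all, and this settles the case of toric Fano varieties (see also \cite{AFOOO,JSmith}). For a non-abelian group it may detect none: over $\CC$ this happens for every non-trivial linear action of $SU(2)$ on a projective space (Example \ref{exm:proj}). The non-abelian analogues of toric varieties are the \emph{spherical} varieties, those on which a Borel subgroup has a dense orbit. Their Fukaya categories have been studied in special cases, such as quadrics \cite{Smith,Sheridan,BP}, certain Grassmannians and flag manifolds \cite{NU,ChoKim,Castronovo}, and multiplicity-free $U(2)$-manifolds \cite{Xiao}.

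Teleman \cite{Teleman} has proposed that the Fukaya categories of flag varieties, with twisted coefficients, are the irreducible categorical representations of $G$, and that the Fukaya category of any Hamiltonian $G$-manifold decomposes in terms of them. Closed-string aspects of this programme are developed in \cite{GMP,PT}. From this point of view, the zero level sees only the trivial representation. In this paper we show that the flag varieties together see everything, and we use this to construct generators.

\subsection{The main results}

We work over $\CC$. Let $G$ be a compact connected Lie group of semisimple rank $r$. Let $X$ be a closed, simply-connected Hamiltonian $G$-manifold with $[\omega]=c_1(X)$. We normalise the moment map $\mu$ so that the equivariant extension of $\omega$ represents $c_1^G(X)$.

Call a coadjoint orbit \emph{special} if it satisfies these conditions with the inclusion as its moment map. There are $2^r$ special orbits, one of which is $\{0\}$. They pass through the weights $2\rho_P$, where $2\rho_P$ is the sum of the roots in the nilradical of a standard parabolic subgroup $P$.

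A block $\alpha$ of $QH(X)$ determines a character of the Pontryagin ring of the based loop group. Using a theorem of Peterson, we match this character with a unique triple $(O,q,\beta)$, where $O$ is a special orbit, $q\in H^2(O;\CC^\times)$, and $\beta$ is a block of the $q$-twisted quantum cohomology of $O$ (Definition \ref{dfn:hw}). We refer to this triple, or just to $O$, as the \emph{highest weight} of $\alpha$. Write $\Delta_\alpha$ for the summand of the diagonal cut out by $\alpha$, write $G_\xi$ for the stabiliser of $\xi\in\mathfrak{g}^*$, and put
\[M_O=\{(x,gx)\ :\ \mu(x)\in O,\ g\in G_{\mu(x)}\}\subset X^-\times X.\]

\begin{thm}\label{thm:A}
Let $\alpha$ be a block of $X$ with highest weight $O$.
\begin{enumerate}
\item[(a)] Every Lagrangian brane with a non-zero component in the summand $\alpha$ meets $\mu^{-1}(O)$. The graph of every Hamiltonian diffeomorphism meets $M_O$; in particular, $\mu^{-1}(O)$ is non-empty and non-displaceable.
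\item[(b)] Suppose that $G_\xi$ acts freely on $\mu^{-1}(\xi)$ for $\xi\in O$. Then $M_O$ is a monotone Lagrangian submanifold and, with a suitable rank one local system, it split-generates $\Delta_\alpha$.
\end{enumerate}
\end{thm}

When $O=0$, part (b) is the complex case of \cite[Theorem 6.2.4]{EL}. When $G$ is a torus, the non-displaceability in (a) is that of the special fibre of Entov and Polterovich \cite{EP}.

Now let $X$ be a smooth Fano variety which is spherical for the complexification of $G$, with a $G$-invariant K\"ahler form in the class $c_1(X)$. The action on $\mu^{-1}(O)$ is then transitive, but usually not free. Our generators lie in the extended Fukaya category $\fF^\#(X)$ of \cite{MWW}. Its objects are chains of Lagrangian correspondences, and it contains the ordinary Fukaya category as a full subcategory.

\begin{thm}\label{thm:B}
Let $X$ be a Fano spherical variety for any $G$, and let $\alpha$ be a block with highest weight $(O,q,\beta)$. Then
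\[Z_O=\{(\mu(x),x)\ :\ \mu(x)\in O\}\subset O^-\times X\]
is a monotone Lagrangian correspondence. Suppose that $\ell$ is a generalised brane in $(O,q)$ with a non-zero component in the summand $\beta$. Then the chain $(\ell,Z_O)$, with finitely many local systems on $Z_O$, split-generates $\fF^\#(X)_\alpha$. This category is homologically smooth, and the closed--open map $QH(X)_\alpha\to\OP{HH}^*(\fF^\#(X)_\alpha)$ is an isomorphism.
\end{thm}

The orbit $O$ may itself be spherical for a smaller group, in which case the theorem can be iterated. Suppose that the simple factors of $G$ have type $A$, $B$ or $D$. Define the \emph{Gelfand--Cetlin chain} $G=G_0\supset G_1\supset\cdots\supset G_m$ as follows. To pass from $G_j$ to $G_{j+1}$, discard the central torus, replace each simple factor $SU(n)$ by $S(U(n-1)\times U(1))$, and replace each simple factor $Spin(n)$ by $Spin(n-1)$, all up to finite covers. Stop when $G_m$ is a torus.

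\begin{thm}\label{thm:C}
Let $X$ be a Fano spherical variety for a group with simple factors of type $A$, $B$ or $D$. Then $\fF^\#(X)$ is homologically smooth and the closed--open map
\[QH(X)\longrightarrow\OP{HH}^*(\fF^\#(X))\]
is an isomorphism. For each block $\alpha$ there are special orbits $O_j$ of the groups $G_j$ such that $\fF^\#(X)_\alpha$ is split-generated by finitely many local systems on a chain of correspondences whose geometric composition is
\begin{equation}\label{eq:L}
L=\{x\in X\ :\ \mu(x)|_{\mathfrak{g}_j}\in O_j\text{ for }0\le j\le m\}.
\end{equation}
If $\mu^{-1}(O_0)$ is orientable, for example if its stabilisers are connected, then $L$ is an orientable embedded monotone Lagrangian. In that case $L$ itself, with finitely many local systems, split-generates the summand.
\end{thm}

No semisimplicity is assumed, and no holomorphic disc has to be counted.

\begin{rmk}
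We do not identify the multiplicity categories in Teleman's decomposition. Nor do we verify the hypothesis on $\ell$ in Theorem \ref{thm:B} for general flag varieties of type $C$, $E$, $F$ or $G$. That non-vanishing statement is all that is needed to extend the generation result to every Fano spherical variety.
\end{rmk}

\subsection{Examples and applications}

Theorem \ref{thm:C} includes toric Fano varieties and the flag varieties of unitary and orthogonal groups. It also gives the following.

\begin{cor}\label{cor:examples}
The conclusions of Theorem \ref{thm:C} hold for:
\begin{enumerate}
\item[(a)] the wonderful compactifications of adjoint groups of type $A$, $B$ or $D$;
\item[(b)] the varieties of complete quadrics;
\item[(c)] all compact Hermitian symmetric spaces, including those of type $C_n$, $E_6$ and $E_7$.
\end{enumerate}
\end{cor}

Theorem \ref{thm:A} needs no sphericity. For instance, it locates the three summands of the quadric 3-fold which are not generated by the Lagrangian $SU(2)$-orbit (Example \ref{exm:quadric}).

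\subsection{Outline of paper}

Section \ref{sct:quilt} fixes conventions and lists the facts about quilts that we use. Section \ref{sct:hw} defines highest weights. Section \ref{sct:moment} proves Theorem \ref{thm:A}, by combining the nilpotence argument of \cite{EL} with the classical shifting trick, which replaces $X$ by $O^-\times X$. Section \ref{sct:orbits} treats the non-embedded compositions that arise from stabilisers. Section \ref{sct:spherical} proves Theorems \ref{thm:B} and \ref{thm:C}, and Section \ref{sct:examples} contains the examples.

\section{Quilted Floer theory}\label{sct:quilt}

We take as given the analytic foundations of monotone Floer theory \cite{Sheridan} and of quilts \cite{WW,MWW}, in the form used in \cite[Section 5]{EL}.

\subsection{Branes}\label{sct:branes}

Every closed symplectic manifold below is simply-connected and has $[\omega]=c_1$. It also carries a \emph{background class} $b\in H^2(X;\CC^\times)$, by which holomorphic curves are weighted. All our results hold for every $b$. Even if $b=1$ on $X$, non-trivial classes are needed on the coadjoint orbits. We give $X^-$ the class $b^{-1}(-1)^{w_2(X)}$, and products the product class. The diagonal is then a brane, and
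\[QH(X^-)\cong HF(\Delta,\Delta)\cong QH(X).\]

Let $L$ be a closed connected monotone Lagrangian, and let $\hat L$ be its orientation double cover. A \emph{brane} on $L$ is a finite-rank local system $E$ on $\hat L$, twisted by the class $b\cdot(-1)^{w_2(\hat L)}$. If $L$ is oriented and $E$ is supported on one sheet, this is the usual notion. Floer complexes are generated by lifts of chords to the double covers, and polygons are counted together with lifts of their boundaries. Two branes on $L$ determine an ordinary $\ZZ/2$-graded local system $\OP{Hom}(E,E')$ on $L$.

We require the monodromy-weighted count $\mm_0(E)$ of Maslov 2 discs to be a scalar \cite{Konstantinov}. By Schur's lemma this holds when $E$ is irreducible. There are no morphisms between branes with different values of $\mm_0$.

We admit a non-orientable Lagrangian only if it comes with a compatible almost complex structure for which it bounds no holomorphic disc of Maslov index one. This condition is $C^0$-open, by Gromov compactness \cite{IS}. Along a boundary arc or seam labelled by such a Lagrangian, we use only structures close to the given one; for a product, we use the product structure. Every disc bubble then has index at least two, which is what the constructions of the categories and functors below require of the minimal Maslov number. The geometric composition theorem will be applied only to orientable Lagrangians.

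A \emph{generalised brane} in $X$ is a chain of branes in correspondences leading from a point to $X$. These are the objects of $\fF^\#(X)$. We pass to split-closed triangulated envelopes without changing notation. We write $K^T$ for the transpose of $K$, which is a generalised brane in $X^-$. Products of generalised branes are formed term by term, after inserting diagonals to equalise their lengths.

\subsection{Blocks}

The block decomposition $QH(X)=\bigoplus_\alpha QH(X)_\alpha$ gives orthogonal decompositions $\Delta=\bigoplus\Delta_\alpha$ and $\fF^\#(X)=\bigoplus\fF^\#(X)_\alpha$ \cite[Section 4]{EL}. We write $K_\alpha$ for the components of an object $K$. Each block has residue field $\CC$. By the K\"unneth formula, the blocks of a product are the tensor products $\beta\otimes\alpha$ of blocks of the factors.

\subsection{Functors}

We use three standard facts.

\smallskip
\noindent\textbf{(F1)} For a generalised brane $\ell$ in $Y$, concatenation $N\mapsto(\ell,N)$ is an $A_\infty$-functor $\fF(Y^-\times X)\to\fF^\#(X)$ \cite[Theorem 1.1]{MWW}. It takes a product $N_Y^T\times N_X$ to $CF(N_Y,\ell)\otimes N_X$, compatibly with the actions of $QH(Y)$ and $QH(X)$ on the two factors.

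\smallskip
\noindent\textbf{(F2)} If two consecutive orientable correspondences have transverse, embedded composition, then replacing them by that composition does not change the isomorphism class of an object \cite{WWcomp,LL,MWW}. Area and index are preserved under this operation \cite[Lemma 2.1.2]{WWcomp}, so monotonicity is preserved too.

\smallskip
\noindent\textbf{(F3)} The formula $\mathbf{M}(N)(K_0,K_1)=CF(K_0^T\times K_1,N)$ defines an $A_\infty$-functor from $\fF^\#(X^-\times X)$ to bimodules over $\fF^\#(X)$. It takes $\Delta$ to the diagonal bimodule, inducing the closed--open map on endomorphisms. It takes products to Yoneda bimodules, and is full and faithful on products. The functor counts quilted strips with punctures along the lines labelled by $K_0$, $K_1$ and $N$. See \cite[Section 7]{AS}, \cite[Section 3]{Smith} and \cite{Ganatra} for embedded Lagrangians; generalised branes are included by inserting strips, as in \cite{MWW}.

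\begin{dfn}
A finite set of generalised branes $L_i$ in $X$ \emph{resolves} the block $\alpha$ if the products $L_i^T\times L_j$ split-generate $\Delta_\alpha$.
\end{dfn}

The next lemma is the usual resolution of the diagonal argument \cite{AS,Smith}.

\begin{lma}\label{lma:resolve}
If the $L_i$ resolve $\alpha$, then $\fF^\#(X)_\alpha$ is non-zero, homologically smooth, and split-generated by the $(L_i)_\alpha$. Moreover, the closed--open map $QH(X)_\alpha\to\OP{HH}^*(\fF^\#(X)_\alpha)$ is an isomorphism.
\end{lma}
\begin{proof}
The functor $\mathbf{M}$ is full and faithful on the subcategory split-generated by products, and this contains $\Delta_\alpha$. So the diagonal bimodule of $\fF^\#(X)_\alpha$ has endomorphism ring $QH(X)_\alpha\neq0$, and it is split-generated by the Yoneda bimodules of the $L_i$. Tensoring with an object $K$ of the summand shows that $K$ is split-generated by the objects $CF(L_i,K)\otimes L_j$.
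\end{proof}

\section{Highest weights}\label{sct:hw}

\subsection{The Savelyev--Seidel homomorphism}

The identity component $\Omega_0G$ of the based loop group is the loop group of the simply-connected cover $G_{sc}$ of $[G,G]$. Its homology is a Hopf algebra, which is polynomial on $r$ generators of positive even degree. Thus
\[\zZ=\OP{Spec}H_*(\Omega_0G;\CC)\]
is a commutative algebraic group, whose identity element is the augmentation.

A loop in $G_{sc}$ is the clutching function of a fibration over $S^2$ with fibre $X$. Counting holomorphic sections in families of such fibrations gives a ring homomorphism \cite{Savelyev,Chow1}
\[S_X\colon H_*(\Omega_0G;\CC)\to QH(X).\]
Each section has a class in $H_2^{G_{sc}}(X)=H_2(X)$, and we weight it by the value of $b$ on that class. The \emph{character} $\chi_\alpha\in\zZ$ of a block $\alpha$ is the composition of $S_X$ with the residue map of $\alpha$.

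\begin{lma}\label{lma:product}
For the diagonal action on $Y\times X$, we have $\chi_{\beta\otimes\alpha}=\chi_\beta\,\chi_\alpha$ in $\zZ$.
\end{lma}
\begin{proof}
Let $f\colon B\to\Omega_0G$ be a smooth cycle. Pairs consisting of a point of $B$ and a holomorphic section form pseudocycles $\mathcal{M}_X\to B\times X$, by evaluation in a fixed fibre. Let $\sigma_X\in H^*(B)\otimes QH(X)$ be the weighted sum of their dual classes. Restricting the family to cycles in $B$ shows that $S_X(f_*c)=\langle\sigma_X,c\rangle$ for all $c\in H_*(B)$.

For generic split data, $\mathcal{M}_{Y\times X}$ is the transverse fibre product $\mathcal{M}_Y\times_B\mathcal{M}_X$. Hence $\sigma_{Y\times X}$ is the cup product of $\sigma_Y$ and $\sigma_X$ over $B$. Evaluating on $[B]$ shows that $S_{Y\times X}$ is the composition of the coproduct with $S_Y\otimes S_X$.
\end{proof}

\subsection{Peterson's stratification}

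\begin{thm}[Peterson; Lam--Shimozono \cite{LS}; Chow \cite{Chow2,Chow3}]\label{thm:peterson}
Every point of $\zZ$ is the character $\chi_\beta$ of exactly one triple $(O,q,\beta)$, where $O$ is a special orbit, $q$ is a background class on $O$, and $\beta$ is a block of $(O,q)$.
\end{thm}

We recall how this form of the statement follows from the references. It suffices to treat a simple, simply-connected group. Then $\zZ$ is the centraliser of a principal nilpotent element $e$ of the Langlands dual Lie algebra. By \cite{Chow2}, the map $S_O$ for $O=G_\CC/P$ is the homomorphism of Peterson and Lam--Shimozono. By \cite[Theorem B]{Chow3}, with the equivariant parameters set to zero, it identifies the spectrum of $QH(G_\CC/P)[q^{-1}]$ with
\[\zZ\cap B_-^\vee w_0w_PB_-^\vee.\]
The points of this spectrum are the pairs $(q,\beta)$.

These strata are disjoint, and they cover $\zZ$. Indeed, suppose that $b_1\dot wb_2$ fixes $e$, with $b_i\in B_-^\vee$. Then $\dot w$ carries $b_2\cdot e$ to $b_1^{-1}\cdot e$. Both of these have a non-zero component along every simple root, and no component along the other positive roots. So $w$ sends every simple root to a simple root or a negative root, and the elements with this property are exactly the $w_0w_P$.

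As a Hamiltonian $G$-manifold, $O^-$ is the special orbit $-O$. We identify its blocks with those of $O$ through the diagonal. Apply Theorem \ref{thm:peterson} to $\chi_\alpha^{-1}$ and use Lemma \ref{lma:product}. This gives existence and uniqueness in the following definition.

\begin{dfn}\label{dfn:hw}
The \emph{highest weight} of a block $\alpha$ of $X$ is the unique triple $(O,q,\beta)$ for which the block $\beta\otimes\alpha$ of $O^-\times X$ has trivial character.
\end{dfn}

\section{The moment correspondence}\label{sct:moment}

\subsection{The functor}\label{sct:functor}

Consider the moment correspondence
\[C=\{(g,\mu(gx),x,gx)\}\subset(T^*G)^-\times X^-\times X.\]
For a character $\rho$ of $\pi_1(G)$, write $G_\rho$ for the zero-section with the corresponding local system. We check that the construction of \cite[Sections 5.3 and 6.1]{EL} applies to $C$ and $G_\rho$ in our setting.

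First, $b$ pulls back trivially under an orbit map $G\to X$. This is because $H_2(G)$ is generated by the homology of a maximal torus, and that torus has a fixed point in $X$. So the twisting class of $C\cong G\times X$ vanishes, and $C$ carries a rank one brane.

Second, the chain $(G,C)$ is admissible. By \cite[Remark 5.3.2]{EL}, we need only check monotonicity for annuli with boundary on $G\times\Delta$ and $C$. Both Lagrangians are monotone and have fundamental group $\pi_1(G)$, so one annulus in each class of $\pi_1(G)$ suffices. Take a cocharacter $\gamma$ and a fixed point $x$ of the maximal torus, and use the annulus $(\gamma(s),t\mu(x),x,x)$. Up to signs, its area is $\langle\mu(x),\gamma\rangle$ and its index is twice the sum of the weights of $\gamma$ on $T_xX$. The monotonicity relation between them is our normalisation of $\mu$.

\begin{thm}[Evans--Lekili \cite{EL}; Chow {\cite[Theorem 1.5]{Chow1}}]\label{thm:functor}
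There is an exact functor $\fC$ from the derived wrapped Fukaya category of $T^*G$ to $\fF(X^-\times X)$ such that $\fC(T_1^*G)\cong\Delta$ and $\fC(G_\rho)\cong(G_\rho,C)$. The induced map
\[H_*(\Omega G)=HW(T^*_1G,T^*_1G)\to HF(\Delta,\Delta)=QH(X)\]
restricts to $S_X$ on $H_*(\Omega_0G)$.
\end{thm}

Chow's comparison holds over the group ring of section classes, so it specialises to every background class. The cotangent fibre generates the source \cite{Abouzaid}. Hence the image of $\fC$ is split-generated by $\Delta$, and $\fC$ is a direct sum of functors $\fC_\gamma$ indexed by the blocks $\gamma$ of $X$.

\subsection{Nilpotence}

The next statement is the Koszul argument of \cite{EL}, arranged so that it does not depend on the geometry of $\mu^{-1}(0)$.

\begin{prp}\label{prp:koszul}
Let $\gamma$ be a block of $X$. If $\chi_\gamma=1$, then $\fC(G_\rho)$ split-generates $\Delta_\gamma$ for some $\rho$. If $\chi_\gamma\neq1$, then $\fC_\gamma(G_\rho)=0$ for all $\rho$.
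\end{prp}
\begin{proof}
Identify the source of $\fC$ with perfect modules over $A=C_{-*}(\Omega G)$. Then $G_\rho$ becomes a one-dimensional module $\CC_\rho$. Since $\Omega G$ is a double loop space, the Noetherian ring $H(A)=H_*(\Omega_0G)\otimes\CC[\pi_1G]$ acts on all perfect modules by natural endomorphisms, compatibly with exact triangles. Fix a homogeneous $x\in H(A)$. The modules $K$ for which $\fC_\gamma(x_K)$ is nilpotent form a thick subcategory, and so do those for which it is invertible. So either property passes from $A$ to every perfect module.

Suppose that $\chi_\gamma=1$. The kernel $\mathfrak{n}$ of $H(A)\to QH(X)_\gamma\to\CC$ is then the annihilator of $\CC_\rho$ for some $\rho$. Choose homogeneous generators $x_1,\dots,x_k$ of $\mathfrak{n}$. Put $K_0=A$, and let $K_i$ be the cone of $x_i$ acting on $K_{i-1}$. Each $x_i$ is nilpotent on $\fC_\gamma(A)=\Delta_\gamma$, and hence on $\fC_\gamma(K_{i-1})$. The cone of a nilpotent endomorphism split-generates its source \cite[Corollary 3.1.3]{EL}. By induction, $\fC_\gamma(K_k)$ split-generates $\Delta_\gamma$.

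The cohomology of $K_k$ is finitely generated and killed by a power of $\mathfrak{n}$, so it is finite-dimensional. As $A$ is non-positively graded, truncation exhibits $K_k$ as an iterated extension of shifts of $\CC_\rho$. This proves the first claim.

If $\chi_\gamma\ne1$, some $x$ of negative degree is invertible on $\Delta_\gamma$, and hence on $\fC_\gamma(\CC_\rho)$. But $x$ acts on $\CC_\rho$ by an element of $H^{<0}(G)=0$. So $\fC_\gamma(\CC_\rho)=0$.
\end{proof}

\subsection{The shifting trick}\label{sct:shift}

Let $\alpha$ have highest weight $(O,q,\beta)$. Put
\[X'=O^-\times X,\qquad\mu'(\xi,x)=\mu(x)-\xi,\qquad\gamma=\beta\otimes\alpha.\]
Let $C'$ be the moment correspondence of $X'$. Proposition \ref{prp:koszul} gives a character $\rho$ such that
\begin{equation}\label{eq:shift}
(G_\rho,C')\text{ split-generates }\Delta_\gamma\text{ in }(X')^-\times X'.
\end{equation}

Regard $(X')^-\times X'$ as the space of correspondences from $O^-\times O$ to $X^-\times X$. By (F1), each generalised brane $\Theta$ in $O^-\times O$ gives an exact functor
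\[\Psi_\Theta\colon\fF((X')^-\times X')\to\fF^\#(X^-\times X).\]
The diagonal of $X'$ is the product of the diagonals of $O$ and $X$, so
\begin{equation}\label{eq:contract}
\Psi_\Theta(\Delta_\gamma)\cong HF(\Delta_{\beta},\Theta)\otimes\Delta_\alpha.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(a) Let $N$ be a brane in $X^-\times X$ with $HF(N,\Delta_\alpha)\ne0$, and put $N'=\Delta_O\times N$. Then
\[HF(N',\Delta_\gamma)=QH(O)_\beta\otimes HF(N,\Delta_\alpha)\neq0.\]
By \eqref{eq:shift}, $N'$ has non-zero Floer cohomology with $(G_\rho,C')$, so $G\times N'$ meets $C'$. An intersection point consists of $g\in G$, $\xi\in O$ and $x\in X$ with $\mu(x)=\xi$, $g\xi=\xi$ and $(x,gx)\in N$. Thus $N$ meets $M_O$. Now take $N=K^T\times K$ with $K_\alpha\neq0$, or take $N$ to be the graph of a Hamiltonian diffeomorphism.

(b) The hypothesis says that $G$ acts freely on $(\mu')^{-1}(0)$, so $0$ is a regular value of $\mu'$. The chain $(G,C')$ therefore has embedded composition
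\[M'=\{(y,gy)\ :\ \mu'(y)=0,\ g\in G\}\cong G\times(\mu')^{-1}(0).\]
The projection $M'\to O\times O$ is a submersion, being equivariant for the transitive action of $G\times G$. So $(\Delta_O,M')$ also has embedded composition, namely $M_O$. All these Lagrangians are orientable. By (F2), $M_O$ is monotone and inherits a rank one brane isomorphic to $\Psi_{\Delta_O}(M')$. Apply $\Psi_{\Delta_O}$ to \eqref{eq:shift}. By \eqref{eq:contract}, $M_O$ split-generates $QH(O)_\beta\otimes\Delta_\alpha$, which contains $\Delta_\alpha$ as a summand.
\end{proof}

\begin{rmk}
Let $O$ be any special orbit satisfying the freeness hypothesis. Every choice of $q$ and $\rho$ gives a brane on $M_O$ in this way. By the second half of Proposition \ref{prp:koszul}, these branes are orthogonal to $\Delta_\alpha$ unless $\alpha$ has highest weight $O$.
\end{rmk}

\section{Lagrangian orbits}\label{sct:orbits}

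\subsection{Statement}

\begin{setup}\label{stp}
The manifold $X$ is K\"ahler, $G$ acts by isometries, and $Z=\mu^{-1}(0)$ is either empty or a single orbit $G/H$.
\end{setup}

The composition of $(G,C)$ is now the map $G\times Z\to Z\times Z$, $(g,x)\mapsto(x,gx)$. This is a fibre bundle with fibre $H$, so (F2) does not apply. The following is a substitute.

\begin{prp}\label{prp:orbit}
In Setup \ref{stp}, if $Z$ is not Lagrangian then $\fC(G_\rho)=0$. If $Z$ is Lagrangian, then $\fC(G_\rho)$ is split-generated by finitely many products $(Z,E_1)^T\times(Z,E_2)$ of branes on $Z$.
\end{prp}

The first claim is easy. The orbit $Z$ is isotropic. If it is not Lagrangian, a generic Hamiltonian perturbation $\Delta'$ of $\Delta$ misses $Z\times Z$, for dimension reasons. Then $G\times\Delta'$ misses $C$, so $\fC(G_\rho)$ is orthogonal to $\Delta$. Since it is also split-generated by $\Delta$, it vanishes.

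For the rest of this section, $Z$ is Lagrangian of dimension $n$. We first check that it is admissible in the sense of Section \ref{sct:branes}.

\begin{lma}\label{lma:Z}
The Lagrangian $Z$ is monotone and bounds no holomorphic disc of Maslov index one. If $E_1$ and $E_2$ are branes on $Z$ with $\mm_0(E_1)\neq\mm_0(E_2)$, then $H^*(Z;\OP{Hom}(E_1,E_2))=0$.
\end{lma}
\begin{proof}
The area class and half the Maslov class have equivariant lifts to $H^2_G(X,Z;\RR)$. These have the same image in $H^2_G(X;\RR)$, by the normalisation of $\mu$. Their difference therefore comes from $H^1_G(Z;\RR)=H^1(BH;\RR)=0$.

All holomorphic discs on $Z$ are regular, because the infinitesimal action provides holomorphic sections which span $TZ$ along the boundary \cite[Section 3]{ELchiang}. Discs of index one with a boundary marked point would thus form a manifold of dimension $n-1$. It would map equivariantly, and hence surjectively, to the $n$-manifold $Z$. So there are no such discs.

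The pearl differential \cite{BC} for the pair $(E_1,E_2)$ therefore has the form $d=d_0+d_2+d_3+\cdots$, where $d_0$ is the Morse differential and $d_j$ has degree $1-j$. It satisfies $d^2=\pm(\mm_0(E_2)-\mm_0(E_1))$. The degree zero part of this equation says that $d_0d_2+d_2d_0$ is a non-zero scalar, so $d_0$ is acyclic.
\end{proof}

\subsection{The local model}

In $W=(T^*G)^-\times X^-\times X$, consider
\[\Lambda=G\times Z\times Z,\qquad K_0=G_\rho^T\times\Delta,\qquad K_1=C.\]
By the equivariant Weinstein theorem, a neighbourhood of $Z$ is identified with a neighbourhood of the zero-section in $T^*Z$, together with its moment map. This identifies a neighbourhood $U$ of $\Lambda$ with a disc bundle in $T^*\Lambda$. In $U$, the Lagrangians $K_0$ and $K_1$ are the conormal bundles of
\[S_0=\{(g,x,x)\},\qquad S_1=\{(g,x,gx)\}.\]
These submanifolds are transverse, since $G$ is transitive on $Z$. We have $K_i\cap\Lambda=S_i$ and $K_0\cap K_1=S_0\cap S_1$, both in $W$ and in $T^*\Lambda$.

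Let $\eE$ contain one irreducible brane on $\Lambda$ from each isomorphism class, up to shift. Each is a summand of a product $G_{\rho'}^T\times(Z,E_1)^T\times(Z,E_2)$ with $E_1,E_2$ irreducible, and has $\mm_0=\mm_0(E_2)-\mm_0(E_1)$. Let $\eE_0\subset\eE$ consist of those with $\mm_0=0$, which is the value taken on $K_0$ and $K_1$.

For a set of objects $\eE'$, consider the cone of the bar map
\[Q(\eE')=\OP{Cone}\Big(\bigoplus_{k\ge0}\ \bigoplus_{E_i\in\eE'}\hom(E_k,K_1)\otimes\cdots\otimes\hom(K_0,E_0)[k]\to\hom(K_0,K_1)\Big).\]
It computes the morphisms from $K_0$ to $K_1$ in the Verdier quotient by $\eE'$ \cite{Drinfeld,LO}. We can form it with the Floer complexes of $W$ or with those of $T^*\Lambda$. In the second case we write $Q_{loc}$.

\begin{lma}\label{lma:local}
The complex $Q_{loc}(\eE_0)$ is acyclic.
\end{lma}
\begin{proof}
\emph{Step 1: we may replace $\eE_0$ by $\eE$.} Let $E\in\eE\setminus\eE_0$. By the K\"unneth formula and Lemma \ref{lma:Z}, the Floer cohomology in $T^*\Lambda$ from $K_0$ to $E$ vanishes, as does that from any member of $\eE_0$ to $E$. So every word in the bar complex which involves such an $E$ has an acyclic tensor factor. Filtering by length shows that $Q_{loc}(\eE_0)\to Q_{loc}(\eE)$ is a quasi-isomorphism.

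Let $H^0$ be the identity component of $H$, and let $\tilde Z=G/H^0$. This is an orientable finite Galois cover of $Z$. Put $\tau=b\cdot(-1)^{w_2(\tilde Z)}\in H^2(\tilde Z;\CC^\times)$. We treat the cases $\tau=1$ and $\tau\neq1$ separately.

\emph{Step 2: the case $\tau=1$.} Let $p\colon\tilde\Lambda=G\times\tilde Z\times\tilde Z\to\Lambda$ be the covering. Polygons lift to $T^*\tilde\Lambda$, so we have pull-back and push-forward functors $p^*$ and $p_*$. Both preserve the subcategories generated by branes on the zero-sections. The composite $p_*p^*$ is tensor product with $p_*\CC$, and so contains the identity functor as a summand. It therefore suffices to prove the vanishing in $T^*\tilde\Lambda$.

There the background class is $w_2(\tilde\Lambda)$. By the theorem of Nadler and Zaslow \cite{NZ,Nadler}, the Fukaya category is equivalent to the category of constructible complexes on $\tilde\Lambda$. A local system on the conormal bundle of a closed submanifold corresponds to a shifted local system on that submanifold. Our two conormal bundles are disjoint at infinity, so no perturbation is needed there.

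Let $F_0,F_1$ be the sheaves corresponding to $p^*K_0,p^*K_1$. Let $\mathcal{L}$ be the category of bounded complexes with locally constant cohomology of finite rank, and let $\pi\colon\tilde\Lambda\to\tilde Z\times\tilde Z$ be the projection. Since $K_0$ is a product, we have $F_0=R\otimes\pi^*F_0'$, where $R$ is a rank one local system pulled back from $G$.

Consider the complexes $F$ for which $\pi_*(R^{-1}\otimes F)$ has locally constant cohomology. They form a triangulated subcategory containing $\mathcal{L}$. It also contains $F_1$, because $p^{-1}(S_1)\to\tilde Z\times\tilde Z$ is a proper submersion. For any such $F$, adjunction shows that every morphism $F_0\to F$ factors through
\[R\otimes\pi^*\pi_*(R^{-1}\otimes F)\in\mathcal{L}.\]
A morphism from $F_0$ to $F_1$ in the quotient by $\mathcal{L}$ is represented by a diagram $F_0\to F\leftarrow F_1$, where the second arrow has its cone in $\mathcal{L}$. Then $F$ lies in the above subcategory, so the morphism is zero.

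\emph{Step 3: the case $\tau\ne1$.} The class $\tau$ pulls back trivially to $G$: we saw this for $b$ in Section \ref{sct:functor}, and $T\tilde Z$ becomes trivial on $G$. By the Serre exact sequence of $H^0\to G\to\tilde Z$, the class $\tau$ is the transgression of a character of $\pi_1(H^0)$. This character does not extend to $\pi_1(G)$, so it is non-trivial on the kernel of $\pi_1(H^0)\to\pi_1(G)$. Let $x\in Z$ be the point with stabiliser $H$. We obtain a loop $c$ in $H^0$, bounding a disc $\delta$ in $G$, such that $\tau$ is non-trivial on the sphere $\delta x$. In particular there are no branes on $\Lambda$, and we must show that $HF(K_0,K_1)=0$ in $T^*\Lambda$.

This group is the cohomology of the clean intersection $S_0\cap S_1$ with coefficients in a rank one local system \cite{Pozniak}. Conormal bundles are canonically branes for the background class $w_2(\Lambda)$. So the brane structures on $K_0$ and $K_1$ trivialise the twisting class of $\Lambda$ over $S_0$ and $S_1$. The local system is the ratio of these trivialisations, up to orientation lines which extend over the $S_i$.

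For $h\in H$, the loop $(hc,x,x)$ bounds the disc $(h\delta,x,x)$ in $S_0$ and the disc $(h\delta,x,h\delta x)$ in $S_1$. The monodromy along it is the value of the twisting class on the union of these discs, which is $\tau(\delta x)^{\pm1}\ne1$. Now $S_0\cap S_1\to Z$ is a bundle with fibre $H$, and we have shown that the local system is non-trivial on every component of the fibre. A non-trivial rank one local system on a connected Lie group has no cohomology. The Leray spectral sequence completes the proof.
\end{proof}

\subsection{Adding the remaining curves}

\begin{lma}\label{lma:global}
The complex $Q(\eE_0)$, formed in $W$, is acyclic.
\end{lma}
\begin{proof}
We interpolate between $Q$ and $Q_{loc}$ over a graded polynomial ring.

\emph{Step 1: choices.} Let $\lambda$ be the canonical one-form on $U$. Choose the Weinstein chart so that the cotangent fibres are orthogonal to $Z$. The Sasaki almost complex structure on $T^*Z$ then agrees with the complex structure of $X$ along $Z$. If $U$ is small, we can therefore find an almost complex structure on $W$ which is Sasaki on $U$ and is $C^0$-close to the given one. We keep it fixed near $\partial U$, and take all Hamiltonian perturbations to be supported in the interior of $U$. For the pair $(\Lambda,\Lambda)$ we use a small Morse function.

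All generators of the Floer complexes lie in $U$. They receive integer degrees from the standard gradings of conormal bundles. These degrees are bounded, and they are non-negative for the pair $(\Lambda,\Lambda)$.

\emph{Step 2: positivity.} Put $V=U\cup K_0\cup K_1$. The gradings define a relative Maslov class $m\in H^2(W,V;\ZZ)$. Since $\lambda$ vanishes on $K_i\cap U$, we also have a relative class $[\omega,\lambda]\in H^2(W,V;\RR)$. We claim that $m=2[\omega,\lambda]$.

The difference is the coboundary of a class $\eta\in H^1(V;\RR)$. Since $\Lambda$ is monotone, we can alter $\eta$ by a class from $W$ so that it vanishes on $U$. The restrictions $H^1(K_i)\to H^1(S_i)$ are injective, because $K_i\cong G\times X$ and $S_i\cong G\times Z$. So $\eta$ vanishes on each $K_i$. The sets $K_i\cap U$ are connected and $K_0\cap K_1\subset U$, so the Mayer--Vietoris sequence gives $\eta=0$.

Let $u$ be a polygon contributing to $Q(\eE_0)$, and let $\Sigma$ be the part of its domain which maps outside $U$. Then
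\[\tfrac12m(u)=\int_\Sigma u^*\omega-\int_{u^{-1}(\partial U)}u^*\lambda.\]
The map $u|_\Sigma$ is holomorphic and the almost complex structure has contact type along $\partial U$. Hence the last integral is non-positive, as in \cite[Lemma 7.2]{AbSe}. So $m(u)\ge0$, with equality exactly when $u$ stays in $U$. The same inequality confines all polygons in $T^*\Lambda$ to $U$.

Weight each polygon by $t^{m(u)}$, where $t$ has integer degree one. Signs are still governed by the original $\ZZ/2$-grading, in which $t$ is even. By the index formula, this gives a graded $A_\infty$-structure over $\CC[t]$. We obtain a complex $Q_t$ of free graded $\CC[t]$-modules, with
\[Q_t/tQ_t=Q_{loc}(\eE_0),\qquad Q_t/(t-1)Q_t=Q(\eE_0).\]
By Lemma \ref{lma:local}, $t$ acts bijectively on $H(Q_t)$.

\emph{Step 3: a lower bound on degrees.} Let $\mathcal{A}$ be the category over $\CC[t]$ with objects $\eE_0$. The bar complex computes the derived tensor product over $\mathcal{A}$ of the modules $\mathcal{M}_1=\hom(-,K_1)$ and $\mathcal{M}_0=\hom(K_0,-)$. So there is a convergent spectral sequence to its cohomology, starting from
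\[\OP{Tor}_j^{H(\mathcal{A})}\big(H(\mathcal{M}_1),H(\mathcal{M}_0)\big).\]

The category $H(\mathcal{A})$ is non-negatively graded. Its degree zero part embeds in the category of parallel morphisms between irreducible branes. By Schur's lemma it is a sum of $\ZZ/2$-graded division algebras, so it is semisimple. The modules $H(\mathcal{M}_i)$ are bounded below, uniformly in the object. A minimal resolution now shows that $\OP{Tor}_j$ lies in internal degrees at least $j-c$, for a constant $c$ independent of $j$. It therefore lies in total degrees at least $-c$.

Thus $H(Q_t)$ is bounded below. It carries a bijective operator of degree one, so it is zero. Since $Q_t$ is free, $Q_t/(t-1)Q_t$ is acyclic too.
\end{proof}

\subsection{Proof of Proposition \ref{prp:orbit}}

For branes $N'$ in $X^-\times X$ and $N$ in $W$, put
\[\mathcal{B}(N',N)=CF(G_\rho^T\times N',N).\]
Counting quilted strips makes this an $A_\infty$-bimodule. The module $\mathcal{B}(\Delta,-)$ is $\hom(K_0,-)$. The module $\mathcal{B}(-,C)$ is the Yoneda module of $(G_\rho,C)$, and so is represented by $T=\fC(G_\rho)$. Finally, by (F1),
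\[\mathcal{B}(-,G_{\rho'}^T\times N'')\simeq CF(G_\rho^T,G_{\rho'}^T)\otimes\hom(-,N'').\]
Hence, for $E\in\eE_0$, the module $\mathcal{B}(-,E)$ is split-generated by products of branes on $Z$.

Truncate the bar construction to words of bounded length in finitely many objects of $\eE_0$. This gives a directed system of twisted complexes $\Theta_\nu$ on $\eE_0$, with compatible maps $\Theta_\nu\to C$. Lemma \ref{lma:global} says that
\[\varinjlim_\nu H\mathcal{B}(N',\Theta_\nu)\longrightarrow H\mathcal{B}(N',C)\]
is an isomorphism for $N'=\Delta$. It is therefore an isomorphism for every $N'$ split-generated by $\Delta$, and in particular for $N'=T$. So the identity of $T$, which lies in $H\mathcal{B}(T,C)$, lifts to $H\mathcal{B}(T,\Theta_\nu)$ for some $\nu$. By the Yoneda lemma, $T$ is a retract of $\mathcal{B}(-,\Theta_\nu)$, which is split-generated by finitely many products of branes on $Z$. \qed

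\section{Spherical varieties}\label{sct:spherical}

\subsection{Reduction to a flag variety}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Use the notation of Section \ref{sct:shift}. Since $X$ is spherical, the preimage of each coadjoint orbit is empty or a single $G$-orbit \cite{Brion}. So the K\"ahler manifold $X'=O^-\times X$ satisfies Setup \ref{stp}, with $(\mu')^{-1}(0)=Z_O$.

By \eqref{eq:shift}, the object $(G_\rho,C')$ is non-zero. Proposition \ref{prp:orbit} then shows that $Z_O$ is Lagrangian, and Lemma \ref{lma:Z} shows that it is monotone. The same proposition, with \eqref{eq:shift}, gives finitely many branes $Z_i=(Z_O,E_i)$ whose products $Z_i^T\times Z_j$ split-generate $\Delta_\gamma$.

Apply the functor $\Psi_\Theta$ with $\Theta=\ell^T\times\ell$. It takes $Z_i^T\times Z_j$ to $L_i^T\times L_j$, where $L_i=(\ell,Z_i)$. By \eqref{eq:contract}, it takes $\Delta_\gamma$ to $HF(\ell_\beta,\ell_\beta)\otimes\Delta_\alpha$. As $\ell_\beta\ne0$, this contains a shift of $\Delta_\alpha$ as a summand. So the $L_i$ resolve $\alpha$, and Lemma \ref{lma:resolve} applies.
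\end{proof}

\subsection{The Gelfand--Cetlin chain}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use induction on the length $m$ of the chain, for all $X$ and all background classes at once. Let $\alpha$ have highest weight $(O_0,q,\beta)$.

If $m=0$, then $G$ is a torus and $O_0$ is a point. We take $\ell$ to be that point and apply Theorem \ref{thm:B}.

Suppose that $m>0$. The orbit $O_0$ is a product of flag varieties of unitary and orthogonal groups. The coadjoint orbits of $U(n)$ and $SO(n)$ are multiplicity-free for $U(n-1)$ and $SO(n-1)$ respectively \cite{GS}. So $O_0$ is a Fano spherical variety for $G_1$, and its normalised moment map is restriction to $\mathfrak{g}_1$. The simple factors of $G_1$ again have type $A$, $B$ or $D$. By induction, the block $\beta$ of $(O_0,q)$ is resolved by branes on a chain of correspondences. By Lemma \ref{lma:resolve}, one of them, $\ell$, has $\ell_\beta\ne0$. Theorem \ref{thm:B} now applies to $\alpha$. Summing over the blocks gives the statements about $\fF^\#(X)$.

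The generators produced in this way lie on a chain
\[O_m=\{0\}\longrightarrow O_{m-1}\longrightarrow\cdots\longrightarrow O_0\longrightarrow X,\]
in which each arrow is a correspondence of the form $Z_{O_j}$. Each $Z_{O_j}$ submerses onto $O_j$ and embeds in the next manifold. So the successive compositions are transverse and embedded, and the last of them is \eqref{eq:L}.

It remains to check that $Z_{O_j}$ is orientable for $j\geq1$, since the final claim then follows from (F2). It suffices to show that stabilisers for the action of $U(n-1)$ on $\mathfrak{u}(n)^*$, and of $SO(n-1)$ on $\mathfrak{so}(n)^*$, are connected. Write a matrix as an $(n-1)\times(n-1)$ corner together with a last column. The centraliser of the corner is a product of unitary groups and at most one special orthogonal group, acting on the eigenspaces. The stabiliser of the column in this centraliser is another such product, and so is connected.
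\end{proof}

\section{Examples and applications}\label{sct:examples}

\subsection{Actions of $SU(2)$}

Here $\zZ$ is an affine line, with coordinate a generator $x\in H_2(\Omega SU(2))$. The special orbits are $\{0\}$ and a sphere $S$. A block has highest weight $S$ exactly when $S_X(x)$ is invertible in it.

\begin{exm}\label{exm:proj}
Let $X=\PP(V)$ for a non-trivial representation $V$. The map $H_2(\Omega SU(2))\to H_2(\Omega SU(V))$ is multiplication by the Dynkin index, which is non-zero. By \cite{LS}, the generator of the latter group maps to a power of the hyperplane class, which is invertible in $QH(X)$. So every block has highest weight $S$. By Theorem \ref{thm:A}, every brane with non-zero Floer cohomology meets $\mu^{-1}(S)$.
\end{exm}

\begin{exm}\label{exm:quadric}
For the action on the quadric 3-fold studied in \cite[Section 7.1]{EL}, it is shown there that $S_X(x)$ vanishes in one block and is invertible in the other three. The first block is generated by the Lagrangian orbit. Every brane which is non-zero in one of the other three meets $\mu^{-1}(S)$.
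\end{exm}

\begin{exm}
Let $X=S\times S$ with the diagonal action, and identify $S$ with the unit sphere in $\RR^3$. Then $QH(X)=\CC[h_1,h_2]/(h_1^2-1,h_2^2-1)$. The class $x$ is primitive, so $S_X(x)=\pm(h_1+h_2)$. By Theorem \ref{thm:C}, the two summands with $h_1=-h_2$ are generated by the antidiagonal. The two with $h_1=h_2$ are generated by the torus
\[\{(u,v)\ :\ |u+v|=1,\ u_3+v_3=0\},\]
which is the exotic torus of \cite{EP}.
\end{exm}

\subsection{Unitary groups}

The special orbits of $U(n)$ are indexed by compositions $n=n_1+\cdots+n_k$. The corresponding Hermitian matrices have the eigenvalue
\[\sum_{j>i}n_j-\sum_{j<i}n_j\qquad\text{with multiplicity }n_i.\]
So the generators of a Fano spherical $U(n)$-variety are found by prescribing the eigenvalues of the successive corners of the moment map, using this finite list. When $X$ is a flag manifold, they are monotone Gelfand--Cetlin fibres, of the kind classified by Cho and Kim \cite{ChoKim}.

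\subsection{Symmetric varieties}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The wonderful compactification of an adjoint group is Fano, and is spherical for the product of two copies of the group \cite[Section 6.1]{BK}. The variety of complete quadrics is Fano and is spherical for the special linear group \cite{Massarenti}. This proves (a) and (b).

For (c), it suffices to treat the irreducible spaces, since products of spherical varieties are spherical. Those of type $A$, $B$ or $D$ are covered directly. A compact Hermitian symmetric space is spherical for every symmetric subgroup of its isometry group \cite{Kobayashi}. We use $U(n)$ for the Lagrangian Grassmannian, $Spin(10)\cdot U(1)$ for the Cayley plane, and $SU(8)/\{\pm1\}$ for the Freudenthal variety. The simple factors of these groups have type $A$ or $D$.
\end{proof}

\end{document}
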